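\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill\rule{2mm}{3mm}\medskip}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\RR}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\xib}{\bar\xi}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{Sharp bounds and limit laws for the fluctuations of a second class particle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fluctuations of a second class particle in the nearest-neighbor exclusion process of arbitrary asymmetry, started in local equilibrium on spatial scale $n$. In the totally asymmetric case Sepp\"al\"ainen obtained the conditional upper bound $n^{2/3}(\log n)^{1/3}$ away from shocks, and conjectured the order $n^{2/3}$. We prove an unconditional upper bound $n^{2/3}$ at all times, for any profile that is Lipschitz and strictly between $0$ and $1$ at the starting point. Under his assumptions on the profile we obtain matching upper and lower tail bounds of type $e^{-cb^3}$, and a limit law with convergence of all moments. More generally, if the Hopf-Lax functional has a unique maximum of order $1+\alpha$, the fluctuations have order $n^{(1+\alpha)/(1+2\alpha)}$, again with sharp tails and a limit law. At the birth of a generic shock the order is $n^{4/7}$. The tail bounds come from one finite-time inequality whose constants do not depend on the profile.
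\end{abstract}

\section{Introduction and results}

Fix $p\ge1$. Let $\eta(t)=(\eta_i(t))_{i\in\ZZ}$ be the exclusion process whose particles attempt jumps to the right at rate $p$ and to the left at rate $p-1$. Up to a reflection and a choice of time unit this is the general asymmetric simple exclusion process (ASEP), and $p=1$ is the totally asymmetric process (TASEP). Put $q=(p-1)/p$, so that $p=1/(1-q)$. The height function $z(t)$ satisfies $z_0(0)=0$ and $z_i(t)-z_{i-1}(t)=\eta_i(t)$. It changes at $i$ by $-1$ when a particle jumps from $i$ to $i+1$, and by $+1$ at the reverse jump.

Suppose $\eta_0(0)=0$, and let $\tilde\eta(0)$ be $\eta(0)$ with a particle added at the origin. When both processes use the same Poisson clocks (the basic coupling, see \cite{lig}), they differ at exactly one site $X(t)$. This is the second class particle.

On the macroscopic level the density solves $\partial_t\rho+\partial_xf(\rho)=0$ with $f(s)=s(1-s)$. Let
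$$
\gamma(v)=\min\{1,(1-v)_+/2\},\qquad g(v)=\int_v^\infty\gamma(s)\,ds .
$$
Thus $g(v)=(1-v)^2/4$ for $|v|\le1$. Given a measurable profile $\rho_0:\RR\to[0,1]$ and a time $t>0$, define
$$
u_0(y)=\int_0^y\rho_0(s)\,ds,\qquad F_x(y)=u_0(y)-tg\Bigl(\frac{x-y}t\Bigr).
$$
By the Hopf-Lax formula the macroscopic height at $(x,t)$ is $\max_yF_x(y)$. Write $I(x,t)$ for the set of maximizers in $[x-t,x+t]$, and $y^-(x,t)\le y^+(x,t)$ for its extreme points. There is a shock at $(x,t)$ when these two differ.

In the hydrodynamic setting we have a sequence of processes $\eta^n$, with second class particles $X_n$, and we assume:
\begin{equation}\label{loceq}
\begin{array}{l}
\mbox{$\rho_0$ is continuous at $0$, and $\rho:=\rho_0(0)\in(0,1)$;}\\[2pt]
\mbox{$(\eta^n_i(0))_{i\ne0}$ are independent with means $n\int_{(i-1)/n}^{i/n}\rho_0$, and $\eta_0^n(0)=0$.}
\end{array}
\end{equation}
The forward characteristic from the origin is then located, at time $t$, at the unique point $r$ with $y^-(r,t)\le0\le y^+(r,t)$. Our subject is the deviation $X_n(nt)-nr$. We abbreviate $I=I(r,t)$, $y^\pm=y^\pm(r,t)$ and $\chi=\rho(1-\rho)$.

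Here is what is known. Sepp\"al\"ainen \cite{sep} considered TASEP with $\rho_0$ continuously differentiable near $0$, $2t\rho_0'(0)<1$ and $I=\{0\}$. Assuming a last-passage tail estimate, he showed that the deviation is at most of order $n^{2/3}(\log n)^{1/3}$, and he conjectured that $n^{2/3}$ is the truth. In equilibrium the exponent $2/3$ was later established for TASEP \cite{fs,bcs} and for ASEP \cite{bs10}, and Landon and Sosoe \cite{ls} proved the tail bound $Ce^{-cb^3}$. Rahman and Vir\'ag \cite{rv} proved that the TASEP second class particle converges to a competition interface of the directed landscape. Their theorem requires the rescaled initial height to lie below a function of linear growth, which excludes profiles with $\rho_0'(0)>0$. Two-sided Bernoulli shocks and fans are treated in \cite{ff,fk}. Most recently, Bufetov and Dordzhiev \cite{bd} found a duality for ASEP and an exact formula for the law of $X(t)$ from arbitrary initial data. They derived the law of $\lim X(t)/t$ in a rarefaction fan, and announced work on the equal-density and shock regimes. That work may overlap with Theorem \ref{limthm}(c) below and with the constant profile case of Theorem \ref{limthm}(a).

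The size of the fluctuations turns out to be governed by the function
$$
\Phi(y)=\max F_r-F_r(y)\ge0 .
$$
If $0\in I$, then $r=(1-2\rho)t$ and, for small $y$,
\begin{equation}\label{Phi}
\Phi(y)=\frac{y^2}{4t}-\int_0^y(\rho_0(s)-\rho)\,ds
\end{equation}
(see Section 2). For the sharp results we assume that, for some $\alpha,\kappa>0$,
\begin{equation}\label{gap}
0\in I\quad\mbox{and}\quad \Phi(y)\sim\kappa|y|^{1+\alpha}\ \mbox{ as $y\to0$,}
\end{equation}
and we set
$$
\sigma_n=n^{(1+\alpha)/(1+2\alpha)} .
$$
The assumptions of \cite{sep} give $\alpha=1$ and $4t\kappa=1-2t\rho_0'(0)$. The generic birth of a shock at $(r,t)$, where $2t\rho_0'(0)=1$, $\rho_0''(0)=0$ and $\rho_0'''(0)<0$, gives $\alpha=3$ and $\sigma_n=n^{4/7}$. A cusp $\rho_0(y)=\rho-{\rm sgn}(y)|y|^\alpha$ with $\alpha<1$ gives an exponent between $2/3$ and $1$.

The proofs have three ingredients. (i) A Hopf-Lax formula for ASEP that holds in distribution. It is a form of the duality of \cite{bd}, and it takes the place of the TASEP variational coupling used in \cite{sep}. (ii) A Gaussian bound on the increments of the height function of the step process, uniform in time, position and length scale. (iii) For the lower bounds, a change of measure.

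We now state the results. Call a process $(V(k))_{k\in\ZZ}$ {\it $A$-subgaussian} if
$$
P\bigl\{|V(j)-V(i)|>v\sqrt{|j-i|}\,\bigr\}\le Ae^{-v^2/A}\qquad\mbox{for all $i,j\in\ZZ$ and $v\ge0$.}
$$
By Hoeffding's inequality $z_k(0)-u_0(k)$ has this property, with an absolute constant $A$, when the $\eta_i(0)$, $i\neq0$, are independent with means $u_0(i)-u_0(i-1)$. The property also holds for deterministic data within bounded distance of $u_0$. The first theorem involves no scaling and no regularity of the profile.

\begin{thm}\label{mainthm}
Let $\rho_0:\RR\to[0,1]$ be measurable, let $\eta_0(0)=0$, and suppose $z_k(0)-u_0(k)$ is $A$-subgaussian. There are constants $c,C>0$, depending only on $p$ and $A$, such that for all $t>0$, all $-t\le x<x'$ and all negative $y\in I(x',t)$,
$$
P\{X(t)\le x\}\le C\exp\Bigl\{-c\,|y|\,\frac{(x'-x)^2}{t^2}\Bigr\}.
$$
The same bound holds for $P\{X(t)\ge x\}$ if $x'<x\le t$ and $y\in I(x',t)$ is positive.
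\end{thm}

In the next theorem the constants depend on $p$, $\rho_0$ and $t$.

\begin{thm}\label{tailthm}
Assume {\rm(\ref{loceq})} and let $t>0$.

{\rm(a)} If $\rho_0(y)-\rho=O(|y|)$ as $y\to0$, then for all $n\ge1$ and $b\ge0$,
$$
P\bigl\{|X_n(nt)-nr|\ge bn^{2/3}\bigr\}\le C\exp\bigl(-c\min\{b^3,\,bn^{2/3}\}\bigr).
$$

{\rm(b)} If {\rm(\ref{gap})} holds and $I=\{0\}$, then for all large $n$, all $0\le b\le cn/\sigma_n$ and either sign,
$$
c\exp\bigl(-Cb^{2+1/\alpha}\bigr)\le P\bigl\{\pm(X_n(nt)-nr)\ge b\sigma_n\bigr\}\le C\exp\bigl(-cb^{2+1/\alpha}\bigr).
$$
\end{thm}

Part (a) removes from the theorem of \cite{sep} the logarithm, the extra hypothesis, both restrictions on $t$, and total asymmetry. Part (b) with $\alpha=1$ proves the conjecture made there.

To describe the limit laws, let $\Psi$ be a continuous function on a closed set that has points on both sides of $0$, and put
$$
H_\Psi(s)=\sup_{v\ge0}\Bigl\{\Psi(v)+\frac{sv}{2t}\Bigr\}-\sup_{v\le0}\Bigl\{\Psi(v)+\frac{sv}{2t}\Bigr\},
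\qquad S(\Psi)=\inf\{s:H_\Psi(s)>0\}.
$$
Thus $S(\Psi)$ is $-2t$ times the right slope at $0$ of the least concave majorant of $\Psi$. Such slopes describe competition interfaces in \cite{rv}, and are classical in monotone estimation \cite{wri}. Let $B$ be a standard two-sided Brownian motion, $\cal A$ an independent stationary Airy$_2$ process, and $\beta=2\chi^{1/3}t^{2/3}$. Under (\ref{gap}) define
$$
Y(v)=\begin{cases}\sqrt{2\chi}\,B(v),&\alpha<1,\\
\sqrt\chi\,B(v)+\chi^{2/3}t^{1/3}{\cal A}(v/\beta),&\alpha=1,\\
\sqrt\chi\,B(v),&\alpha>1,\end{cases}
\qquad Z=S\bigl(v\mapsto Y(v)-\kappa|v|^{1+\alpha}\bigr).
$$
Finally let $\cal B$ be the centered continuous Gaussian process with independent increments, ${\cal B}(0)=0$ and ${\rm Var}\,{\cal B}(y)=|\int_0^y\rho_0(1-\rho_0)|$.

\begin{thm}\label{limthm}
Assume {\rm(\ref{loceq})} and let $t>0$. The following limits hold in distribution, and all moments converge.

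{\rm(a)} If {\rm(\ref{gap})} holds and $I=\{0\}$, then $(X_n(nt)-nr)/\sigma_n\to Z$. For $\alpha=1$, with $a=4t\kappa$,
$$
Z\overset{d}{=}\beta a\cdot\operatorname*{arg\,max}_{v\in\RR}\bigl\{\sqrt2\,B(v)+{\cal A}(v)-av^2\bigr\}.
$$

{\rm(b)} If {\rm(\ref{gap})} holds and $y^-=0<y^+$, then $(X_n(nt)-nr)/\sigma_n\to\min(Z,0)$. If instead $y^-<0=y^+$, the limit is $\max(Z,0)$.

{\rm(c)} If $y^-<0<y^+$ and $0$ is not an isolated point of $I$, then $(X_n(nt)-nr)/\sqrt n\to S({\cal B}|_I)$.
\end{thm}

Case (b) is the instant when the characteristic enters a shock. Case (c) includes $0\notin I$. If $I=\{y^-,y^+\}$, its limit is Gaussian with variance $4t^2(y^+-y^-)^{-2}\int_{y^-}^{y^+}\rho_0(1-\rho_0)$, which extends the formula of \cite{ff}. For totally asymmetric models, height fluctuations of order $\sqrt n$ were described in terms of Hopf-Lax maximizers in \cite{rez,sep2}.

If $\rho_0$ is real analytic near $0$, Theorem \ref{limthm} covers every $t>0$ with one possible exception: an instant when shocks reach the characteristic from both sides at once. There we prove only the upper bound of order $\sqrt n$ given by Theorem \ref{mainthm}. We do not treat jumps beyond nearest neighbors, or joint laws at several times.

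Section 2 collects facts about $F_x$. Ingredient (i) is in Section 3 and ingredient (ii) in Section 4. The last three sections prove the theorems. Apart from standard facts, the only result used without proof is the Airy$_2$ limit of \cite{ach}, and it is needed only in Theorem \ref{limthm} for $\alpha=1$. The constants $c,C$ change from line to line.

\section{Properties of the macroscopic profile}

We have $F_x'(y)=\rho_0(y)-\gamma((x-y)/t)$ almost everywhere. Hence $F_x$ is $1$-Lipschitz, nondecreasing to the left of $x-t$, and nonincreasing to the right of $x+t$. For $x<x'$ the difference $\Gamma=F_{x'}-F_x$ satisfies
\begin{equation}\label{Gamma}
\Gamma(y)=\int_x^{x'}\gamma\Bigl(\frac{s-y}t\Bigr)ds,\qquad
\Gamma'(y)=\frac{|[x,x']\cap[y-t,y+t]|}{2t}\in\Bigl[0,\frac{x'-x}{2t}\Bigr].
\end{equation}

\begin{lm}\label{driftlm}
Let $x<x'$, $\e=(x'-x)/t$ and $y\in I(x',t)$. If $0\le k\le t+(x+x')/2$ and $y<0$, then $F_x(y)-F_x(k)\ge\e(k-y)/4$.
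\end{lm}

{\it Proof.} Since $y$ maximizes $F_{x'}$, the left side is at least $\Gamma(k)-\Gamma(y)$. Since $y\ge x'-t$, for every $j\in[y,k]$ the interval $[j-t,j+t]$ contains the upper half of $[x,x']$. So $\Gamma'\ge\e/4$ on $[y,k]$. \qed

Now assume (\ref{loceq}). If $0\in I$, then $F_r'(0)=0$ gives $\gamma(r/t)=\rho$. This yields $r=(1-2\rho)t$ and (\ref{Phi}). If $0\notin I$, then $r-t\le y^-<0<y^+\le r+t$. In both cases $|r|<t$. By continuity and the monotonicity noted above, (\ref{gap}) and $y^-=0$ imply that for each $K$ and all small $\delta>0$,
\begin{equation}\label{Philow}
\Phi(y)\ge c|y|^{1+\alpha}\qquad\mbox{for $-K\le y\le\delta$.}
\end{equation}
If $I=\{0\}$, this holds on $[-K,K]$.

\begin{lm}\label{footlm}
Suppose $0\in I$ and $\Phi(y)\le K|y|^{1+\alpha}$ near $0$. Then for small $\e>0$ every $y\in I(r-\e,t)$ satisfies $y\le-c\e^{1/\alpha}$, and every $y\in I(r+\e,t)$ satisfies $y\ge c\e^{1/\alpha}$.
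\end{lm}

{\it Proof.} By (\ref{Gamma}), $F_{r-\e}(y)-F_{r-\e}(0)\le\e\max(-y,0)/(2t)$ for all $y$. Let $d=(\e/4tK)^{1/\alpha}$. Because $|r|<t$, for small $\e$ we have
$$F_{r-\e}(-d)-F_{r-\e}(0)=\frac{\e d}{2t}-\Phi(-d)\ge\frac{\e d}{4t}.$$
So all maximizers are at most $-d/2$. The other side is symmetric. \qed

\section{The variational formula}

Let $\zeta(t)$ be the process started from the step $\zeta_i(0)=\ind\{i\le0\}$, and let $\xi_i(t)=\sum_{j>i}\zeta_j(t)$. By time $t$, the rightmost particle and the leftmost hole of $\zeta$ each make at most a Poisson$(pt)$ number of outward steps.

Fix $x\in\ZZ$ and $t>0$, take $\zeta$ independent of $\eta(0)$, and define
\begin{equation}\label{W}
W(k)=z_k(0)-\xi_{x-k}(t),\qquad \omega_k(t)=1-\zeta_{x+1-k}(t).
\end{equation}
Then $\omega$ is an ASEP started from $\ind\{k\le x\}$, and $W(k)-W(k-1)=\eta_k(0)+\omega_k(t)-1$. Call $k$ a {\it rise} if this increment is $+1$. There are no rises far to the right. Far to the left $W$ is nondecreasing, with a limit $W(-\infty)\ge-\infty$.

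Let $G,G_k,G_j'$ be i.i.d.\ and independent of everything else, with $P\{G\ge j\}=q^j$ for $j\ge0$ (here $0^0=1$). Set $\Theta=\max_{j\ge0}(G_j'-j)$ and
$$
M=\max\Bigl\{W(-\infty)+\Theta,\ \max_{k\ {\rm rise}}\,(W(k)+G_k)\Bigr\}.
$$
The next proposition recasts the duality in \cite[Theorem 1.1]{bd}, and the one after it is a variant of \cite[Theorem 1.2]{bd}. Related dualities appear in \cite{cfg}. We include proofs because we need these particular forms.

\begin{prop}\label{varprop}
$z_x(t)+\Theta$ has the same distribution as $M$.
\end{prop}

{\it Proof.} We may take $\eta(0)$ deterministic. Fix $m\in\ZZ$, and let $\varphi(j)=P\{G\le j\}$. This equals $1-q^{j+1}$ for $j\ge0$ and vanishes for $j<0$. Work first on the sites $-N<k\le N$ with closed boundaries. To two configurations $\eta,\omega$ associate the path $W$ with $W(-N)=z_{-N}(0)$ and increments $\eta_k+\omega_k-1$, and put
$$
D(\eta,\omega)=\prod_{j\le W(-N)}\varphi(m-j)\prod_{k\ {\rm rise}}\varphi(m-W(k)).
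$$
We claim that the generator of a bond $(i,i+1)$ has the same effect on $D$ whether it acts on $\eta$ or on $\omega$. There are three cases for the pairs $\eta_i\eta_{i+1}$ and $\omega_i\omega_{i+1}$.

If the pairs are equal, both actions change the path in the same way. If one pair is $00$ or $11$, it cannot move. A jump in the other pair then interchanges a flat step with its neighbor, which leaves $D$ unchanged.

In the last case the pairs are $10$ and $01$, so that $W(i-1)=W(i)=W(i+1)=m-h$ for some $h$. If $h<0$, a factor to the left of $i$ vanishes and there is nothing to prove. If $h\ge0$, the jump $10\to01$ has rate $p$ and inserts the factor $\varphi(h)$, while the jump $01\to10$ has rate $pq$ and inserts the factor $\varphi(h-1)$. The claim follows from
$$
p(\varphi(h)-1)=-pq^{h+1}=pq(\varphi(h-1)-1).
$$

Consequently $ED(\eta(t),\omega(0))=ED(\eta(0),\omega(t))$. On the left, the rises end exactly once at each level in $(W(-N),z_x(t)]$. So the left side is $E\prod_{j\le z_x(t)}\varphi(m-j)=P\{z_x(t)+\Theta\le m\}$. Now let $N\to\infty$ in the graphical construction. Almost surely, for large $N$ the boundaries affect neither $z_x(t)$ nor $\omega(t)$, and $D(\eta(0),\omega(t))=P\{M\le m\mid W\}$. \qed

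From now on $\eta_0(0)=0$, so that $W(0)\le W(-1)$. Write $M=L\vee R$, where $R$ is the maximum of $W(k)+G_k$ over the rises $k>0$, and $L$ is the maximum of the remaining terms. Set $W^-=\max_{k<0}W(k)$ and $W^+=\max_{k\ge0}W(k)$. A maximum of $W$ is first attained at a rise or at $-\infty$. Therefore $L\ge W^-$ and $L\vee R\ge W^-\vee W^+$.

\begin{prop}\label{Xprop}
We have
\begin{equation}\label{X1}
0\le P\{X(t)\le x\}-P\{R\ge L\}\le p\,E\,q^{\,W^-\vee W^+-W(0)} .
\end{equation}
Moreover, for $h\ge1$,
\begin{equation}\label{X2}
\bigl|P\{X(t)\le x\}-P\{W^+>W^-\}\bigr|\le(p+1)P\{|W^+-W^-|\le h\}+C(1+t)q^h .
\end{equation}
\end{prop}

{\it Proof.} Give $\tilde\eta$ the initial height $\tilde z_k(0)=z_k(0)+\ind\{k\ge0\}$. Then $\tilde z_x(t)=z_x(t)+\ind\{X(t)\le x\}$. Proposition \ref{varprop} is unaffected by a constant shift of heights, so $P\{X(t)\le x\}=E(\tilde M-M)$, where $\tilde M$ is built from $\tilde z(0)$ with the same $\zeta$, $G_k$ and $\Theta$.

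The new path is $W(k)+\ind\{k\ge0\}$. It has the same rises as $W$, except that $0$ may become one. Hence $\tilde M$ equals $L\vee(R+1)=M+\ind\{R\ge L\}$, plus a nonnegative term that is at most $(W(0)+1+G_0-W^-\vee W^+)_+$. Since $E(G+1-j)_+=pq^j$ for integers $j\ge0$, we get (\ref{X1}).

Suppose $|W^+-W^-|>h$. Since $W(0)\le W^-\wedge W^+$, the exponent in (\ref{X1}) exceeds $h$. Also, the events $\{R\ge L\}$ and $\{W^+>W^-\}$ agree unless $L>W^-+h$ or $R>W^++h$. The rises to the left of the leftmost hole of $\omega(t)$ end at distinct levels. The other rises lie between that hole and the rightmost particle, so their expected number is at most $2pt$. A union bound gives $P\{L>W^-+h\}+P\{R>W^++h\}\le C(1+t)q^h$, and (\ref{X2}) follows. \qed

\section{Fluctuation bounds for $\xi$}

Put $\xib_i(t)=\xi_i(t)-tg(i/t)$. The goal of this section is the following estimate.

\begin{prop}\label{sgprop}
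There is a constant $A$, depending only on $p$, such that $i\mapsto\xib_i(t)$ is $A$-subgaussian for every $t>0$.
\end{prop}

Let $U_i$ be i.i.d.\ uniform on $(0,1)$. Let $\eta^{\lambda,\mu}$ start from $\ind\{U_i<\lambda\}$ for $i\le0$ and from $\ind\{U_i<\mu\}$ for $i>0$, and let $z^{\lambda,\mu}$ be its height function. All these processes use the same clocks. Then $\zeta=\eta^{1,0}$ and $-\xi=z^{1,0}$. For real $\lambda$ we write $\eta^\lambda=\eta^{\lambda,\lambda}$; at each time this is an i.i.d.\ Bernoulli field.

The basic coupling preserves the order of configurations and the order of height functions. So $z^{\lambda,\mu}$ is nonincreasing in $\lambda$ and nondecreasing in $\mu$. The map $\eta_i\mapsto1-\eta_{1-i}$ preserves the dynamics and sends $\eta^{\lambda,\mu}$ to $\eta^{1-\mu,1-\lambda}$, jointly in law. We refer to it as {\it the symmetry}.

The first lemma rests on an ASEP version of an identity of Rains \cite{rai}. The idea of using it to control characteristics comes from \cite{ejs,ls}.

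\begin{lm}\label{mgflm}
Let $x\in\ZZ$, $\psi(s)=xs-tf(s)$, $\lambda,\mu\in(0,1)$ and $u\ge0$. Then
\begin{align*}
P\bigl\{z_x^{\lambda,\mu}(t)\ge\max\nolimits_{[\mu,\lambda]}\psi+u\bigr\}&\le e^{-4(\lambda-\mu)u}\qquad\mbox{if $\lambda>\mu$,}\\
P\bigl\{z_x^{\lambda,\mu}(t)\le\min\nolimits_{[\lambda,\mu]}\psi-u\bigr\}&\le e^{-4(\mu-\lambda)u}\qquad\mbox{if $\lambda<\mu$.}
\end{align*}
\end{lm}

{\it Proof.} Let $\theta=\int_\mu^\lambda ds/f(s)=\log\frac{\lambda(1-\mu)}{\mu(1-\lambda)}$, and note that $|\theta|\ge4|\lambda-\mu|$. Both bounds follow by Markov's inequality from the identity
\begin{equation}\label{mgf}
\log Ee^{\theta z_x^{\lambda,\mu}(t)}=x\log\frac{1-\mu}{1-\lambda}-t(\lambda-\mu)=\int_\mu^\lambda\frac{\psi(s)}{f(s)}\,ds .
\end{equation}
To prove it, write $z_x(t)=z_x(0)-J(t)$, where $J$ is the net current across $(x,x+1)$. The factor $e^{\theta z_x(0)}$ has mean $((1-\mu)/(1-\lambda))^x$. It tilts the initial law into the product measure $\nu$ with density $\lambda$ on $(-\infty,x]$ and $\mu$ on $(x,\infty)$.

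Let $\Omega$ be the generator of the semigroup $\phi\mapsto E^\eta[e^{-\theta J(t)}\phi(\eta(t))]$. It differs from the exclusion generator only in that the value of $\phi$ after a jump across $(x,x+1)$ is multiplied by $e^{-\theta}$ for a right jump and by $e^\theta$ for a left jump. These factors cancel the change in $\nu$ caused by exchanging sites $x$ and $x+1$. Exchanges across other bonds preserve $\nu$. Hence, for a cylinder function $\phi$, the contribution of any bond $(i,i+1)$ to $\int\Omega\phi\,d\nu$ is
$$
\bigl(p-(p-1)\bigr)\int\bigl[\eta_{i+1}(1-\eta_i)-\eta_i(1-\eta_{i+1})\bigr]\phi\,d\nu=\int(\eta_{i+1}-\eta_i)\phi\,d\nu .
$$
Summing over a long interval of bonds gives $\int\Omega\phi\,d\nu=(\mu-\lambda)\int\phi\,d\nu$. Cylinder functions form a core for $\Omega$, since it is a bounded perturbation of the exclusion generator. Therefore $E^\nu e^{-\theta J(t)}=e^{(\mu-\lambda)t}$, which gives (\ref{mgf}). \qed

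The next lemma is the random walk argument of Bal\'azs and Sepp\"al\"ainen \cite{bs09}.

\begin{lm}\label{ranklm}
Let $\eta\le\eta'$ be in basic coupling, and call the sites where they differ discrepancies.

{\rm(a)} Suppose there is initially a leftmost discrepancy $j$. Let $Q(t)$ be the site where $\eta'$ differs from the process started with the particle of $\eta'(0)$ at $j$ removed. Given the paths of $\eta$ and $\eta'$, the number of discrepancies to the left of $Q(t)$ is stochastically at most $G$.

{\rm(b)} Suppose there is initially a rightmost discrepancy $j$. Let $Q(t)$ be the site where $\eta$ differs from the process started with a particle added to $\eta(0)$ at $j$. Then the same bound holds for the number of discrepancies to the right of $Q(t)$.
\end{lm}

{\it Proof.} (a) Label the discrepancies $0,1,2,\dots$ from the left. By order preservation, $Q(t)$ is one of them. Its label changes only through a clock on a bond that joins two discrepancies, and such a ring affects neither $\eta$ nor $\eta'$. So, given these two paths, the label is a birth and death chain started at $0$. While discrepancies $m$ and $m+1$ are adjacent, it moves $m\to m+1$ at rate $pq$ and $m+1\to m$ at rate $p$. The probability measure with weights proportional to $q^m$ is reversible for these rates at all times, and it is stochastically at most $G$. Couple the chain below a stationary copy. Part (b) follows by the symmetry. \qed

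\begin{lm}\label{sandlm}
Let $x\in\ZZ$, $\e>0$ and $s=\gamma(x/t)$. Outside an event of probability at most $Ce^{-c\e^3t}$,
$$
\zeta_i(t)\ge\eta_i^{s-\e}(t)\ \mbox{ for all $i\le x$},\qquad \zeta_i(t)\le\eta_i^{s+\e}(t)\ \mbox{ for all $i>x$}.
$$
\end{lm}

{\it Proof.} By the symmetry it suffices to prove the first inequality, and we may assume $\e<s$. Put $\delta=\e/4$ and $\lambda_m=s-m\delta$ for $m=1,\dots,4$. We have $\psi'(v)\le-2t(s-v)$ on $[0,s]$. So $\psi$ decreases there, and $\psi(\lambda_3)-\psi(\lambda_2)\ge5t\delta^2$. By Lemma \ref{mgflm}, except with probability $2e^{-8t\delta^3}$,
$$
z_x^{\lambda_1,\lambda_3}(t)\le z_x^{\lambda_1,\lambda_2}(t)<\psi(\lambda_2)+2t\delta^2
\quad\mbox{and}\quad z_x^{\lambda_4,\lambda_3}(t)>\psi(\lambda_3)-2t\delta^2 .
$$
In that case more than $t\delta^2$ discrepancies between $\eta^{\lambda_4,\lambda_3}(t)$ and $\eta^{\lambda_1,\lambda_3}(t)$ lie to the right of $x$, because their number is the difference of the two heights at $x$.

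Let $j$ be the first positive site occupied in $\eta^{\lambda_4,\lambda_3}(0)$. Let $\eta^-$ be the process started with this particle removed, and $Q(t)$ the site where $\eta^-$ and $\eta^{\lambda_4,\lambda_3}$ differ. Lemma \ref{ranklm}(b), applied to $\eta^-\le\eta^{\lambda_1,\lambda_3}$, gives
$$
P\{Q(t)\le x\}\le2e^{-8t\delta^3}+q^{t\delta^2}\le Ce^{-c\e^3t}.
$$
Next apply Lemma \ref{ranklm}(a) to $\eta^{\lambda_4,0}\le\eta^{\lambda_4,\lambda_3}$. Given these two paths, $Q(t)$ is their leftmost discrepancy with probability at least $1-q$. So the probability that they differ somewhere in $(-\infty,x]$ at time $t$ is at most $pP\{Q(t)\le x\}$. If they do not, then on this half line $\eta^{\lambda_4}\le\eta^{\lambda_4,\lambda_3}=\eta^{\lambda_4,0}\le\zeta$. \qed

\begin{lm}\label{onelm}
For all $x\in\ZZ$, $t>0$ and $u\ge0$,
$$P\{|\xib_x(t)|>u\}\le C\exp\bigl(-c\min\{u^{3/2}t^{-1/2},u\}\bigr).$$
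\end{lm}

{\it Proof.} By the symmetry take $x\ge0$. Then $0\le tg(x/t)\le t/4$, and $\xi_x(t)$ is at most a Poisson$(pt)$ variable. This settles $u\ge4pt$. For the remaining $u$ it suffices to show
\begin{equation}\label{one1}
P\{|\xib_x(t)|>61\e^2t\}\le Ce^{-c\e^3t}\qquad\mbox{when $\e\le1/12$ and $\e^3t\ge1$.}
\end{equation}
Let $s=\gamma(x/t)\le1/2$. For $x\le t$ we have $\psi(v)=-tg(x/t)+t(v-s)^2$.

{\it Lower tail.} If $x\ge t$, then $\xib_x\ge0$. Otherwise $-\xi_x\le z_x^{s+\e,s}$, and Lemma \ref{mgflm} gives $P\{\xib_x\le-2\e^2t\}\le e^{-4\e^3t}$.

{\it Upper tail.} If $s<5\e$, let $x_0=\fl{t(1-10\e)}\le x$. Then $5\e\le\gamma(x_0/t)\le6\e$ and $\xib_x\le\xi_{x_0}\le\xib_{x_0}+36\e^2t$. So it is enough to bound $P\{\xib_x>25\e^2t\}$ when $5\e\le s\le1/2$.

Use Proposition \ref{varprop} with Bernoulli initial data of density $s-\e$ on $k\le0$ and $s+\e$ on $k>0$, independent of the $U_i$ and the clocks. Here $W(-\infty)=-\infty$. Since $\Theta\ge0$, Lemma \ref{mgflm} gives
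\begin{equation}\label{one2}
P\{M\le-tg(x/t)-\e^2t\}\le e^{-8\e^3t}.
\end{equation}
We now compare $M$ with $W(0)=-\xi_x$. For $k>0$,
$$W(k)-W(0)=\sum_{i=1}^k\bigl(\eta_i(0)-\zeta_{x+1-i}(t)\bigr).$$
Let $d=\lceil6\e t\rceil\le7\e t$, and apply Lemma \ref{sandlm} at $x$ and at $x-d$. Except with probability $Ce^{-c\e^3t}$, the first $d$ summands are bounded above by i.i.d.\ variables with mean $2\e$, and the later ones by i.i.d.\ variables with mean $-\e$. All these variables take values in $[-1,1]$.

For each of the two centered walks $T_k$, Hoeffding's lemma shows that $\exp(\e T_k-\e^2k/2)$ is a supermartingale. Hence $T_k\le\e^2t+\e k/2$ for all $k$, except with probability $e^{-\e^3t}$. Adding the two bounds gives
$$
W(k)-W(0)\le2\e^2t+3\e d-\e|k|/2\le23\e^2t-\e|k|/2
$$
for all $k\ge0$. Lemma \ref{sandlm} at $x$ and $x+d$ gives the same for $k<0$.

Finally, $G_k\le\e^2t+\e|k|/2$ for all $k$, except with probability $C\e^{-1}q^{\e^2t}$. This is at most $Ce^{-c\e^2t}$, because $\e^{-1}\le\e^2t$. Outside all these events $M\le-\xi_x+24\e^2t$. With (\ref{one2}) this proves (\ref{one1}). \qed

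{\it Proof of Proposition \ref{sgprop}.} Let $d=j-i>0$. We must show that
$$P\{|\xib_i-\xib_j|>\e d\}\le Ce^{-c\e^2d}.$$
We may take $\e\le1$, since
$$
\xib_i-\xib_j=\sum_{i<k\le j}\zeta_k(t)-\int_i^j\gamma(v/t)\,dv .
$$
If $d\ge\e t$, apply Lemma \ref{onelm} at $i$ and $j$ with $u=\e d/2$. If $d<\e t$, then $\gamma(v/t)$ varies by at most $\e/2$ on $[i,j]$. Apply Lemma \ref{sandlm} at $i$ and $j$ with $\e/4$ in place of $\e$. Except with probability $Ce^{-c\e^3t}\le Ce^{-c\e^2d}$, the sum lies between two binomial variables whose means are within $3\e d/4$ of the integral. Hoeffding's inequality completes the proof. \qed

We use the proposition through a standard maximal inequality.

\begin{lm}\label{chainlm}
If $V$ is $A$-subgaussian, $k_0\in\ZZ$, $\e>0$ and $\ell\ge1$, then
$$
P\bigl\{|V(k)-V(k_0)|>\e(\ell+|k-k_0|)\mbox{ for some $k$}\bigr\}\le Ce^{-c\e^2\ell},
$$
where $c,C$ depend only on $A$.
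\end{lm}

{\it Proof.} Let $d$ be a power of $2$. Each $k$ with $|k-k_0|\le d$ is reached from $k_0$ using at most one dyadic interval of each length $2^{-i}d$, and there are $2^{i+1}$ intervals of this length. Except with probability $\sum_i2^{i+1}Ae^{-v^2/A-i}$, the increment over each of them is at most $(v+\sqrt{Ai})\sqrt{2^{-i}d}$. Therefore
$$P\Bigl\{\max_{|k-k_0|\le d}|V(k)-V(k_0)|>v\sqrt d\Bigr\}\le Ce^{-cv^2}.$$
Take $v=\e\sqrt d/2$ and sum over the powers $d\ge\ell$. We may assume here that $\e^2\ell\ge1$. \qed

\section{Proof of Theorem \ref{mainthm}}

The map $\eta_i\mapsto1-\tilde\eta_{-i}$ turns $X$ into $-X$, $u_0(y)$ into $y+u_0(-y)$, and $F_x(y)$ into $x+F_{-x}(-y)$. It changes $A$ by at most a bounded factor. So it is enough to prove the first assertion.

Put $\e=(x'-x)/t$ and $\ell=|y|$. From $x'-t\le y<0$ and $x\ge-t$ we get $\e\le2$ and $\ell\le2t$. We may assume $\e^2\ell\ge100$, so that $\e\ell\ge50$ and $\e t\ge25$. Define $W$ by (\ref{W}) with $\fl x$ in place of $x$. By the hypothesis and Proposition \ref{sgprop}, the process
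$$
V(k)=W(k)-F_x(k)=[z_k(0)-u_0(k)]-\xib_{\fl x-k}(t)+O(1)
$$
is subgaussian, with a constant that depends only on $p$ and $A$.

Let $k_0=\fl y$ and $k_1=\fl{t+(x+x')/2}$. Note that $k_1\ge\e t/2-1$. By Lemma \ref{chainlm}, except with probability $Ce^{-c\e^2\ell}$ we have $|V(k)-V(k_0)|\le\e(\ell+k)/16$ for all $k\ge0$. By Lemma \ref{driftlm} and $|F_x(k_0)-F_x(y)|\le1$, this implies
\begin{equation}\label{main1}
W(k_0)-W(k)\ge\e(\ell+k)/8\qquad\mbox{for $0\le k\le k_1$.}
\end{equation}

It remains to control $k>k_1$. Each rise there requires its own hole of $\zeta(t)$ at a site $\le i:=\fl x-k_1$. Since $i\le-t$, the number of such holes is $\xi_i(t)+i=\xib_i(t)$. Let $h=\e(\ell+k_1)/8$. Because $\ell+k_1\ge\e t/2$, Lemma \ref{onelm} gives $P\{\xib_i(t)>h/2\}\le Ce^{-c\e^2\ell}$. Outside this event too, there are at most $h/2$ rises beyond $k_1$, and at each of them
$$W(k)\le W(k_1)+h/2\le W(k_0)-h/2.$$

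Recall that $L\ge W^-\ge W(k_0)$. Outside the two exceptional events,
$$
P\{R\ge L\mid W\}\le\sum_{k\ge0}q^{\e(\ell+k)/8}+\frac h2\,q^{h/2}\le Ce^{-c\e\ell},
$$
where we used $\e^{-1}\le\e\ell$. By (\ref{main1}) with $k=0$, the exponent in (\ref{X1}) is at least $\e\ell/8$ there. Since $\e\le2$, (\ref{X1}) yields $P\{X(t)\le x\}\le Ce^{-c\e^2\ell}$. \qed

\section{Proof of Theorem \ref{tailthm}}

Apply Theorem \ref{mainthm} at time $nt$ with the profile $\rho_0(\cdot/n)$. For $-t\le x<x'$ and negative $y\in I(x',t)$ we get
\begin{equation}\label{scaled}
P\{X_n(nt)\le nx\}\le C\exp\{-cn|y|(x'-x)^2\},
\end{equation}
and likewise for the right tail. These constants depend only on $p$ and $t$.

{\it Upper bounds.} Let $x=r-\e$ with $\e$ small. If $y^-<0$, take $x'=r$ in (\ref{scaled}), which gives the bound $Ce^{-cn\e^2}$. If $y^-=0$ and $\Phi(y)=O(|y|^{1+\alpha})$, take $x'=r-\e/2$ and use Lemma \ref{footlm}. The right tail is handled in the same way. In either case,
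\begin{equation}\label{upper}
P\{|X_n(nt)-nr|\ge\e n\}\le C\exp\bigl(-cn\min\{\e^{2+1/\alpha},\e\}\bigr)
\end{equation}
for small $\e$. The bound extends to bounded $\e$ by monotonicity. It extends to all $\e$ because $|X_n(nt)|$ is at most a Poisson$(2pnt)$ variable.

Under the hypothesis of (a), (\ref{Phi}) gives $\Phi(y)=O(y^2)$ whenever $0\in I$. So (\ref{upper}) holds with $\alpha=1$, which proves (a). The upper bound in (b) follows on taking $\e=b\sigma_n/n$, since then $n\e^{2+1/\alpha}=b^{2+1/\alpha}$.

{\it Lower bound.} Let $\e=b\sigma_n/n$ be small, and put $d=\e^{1/\alpha}$ and $x'=r-2\e$. By (\ref{Gamma}), (\ref{Philow}) and (\ref{gap}), there is a constant $C_1$ such that
$$
F_{x'}(y)-F_{x'}(0)\le\begin{cases}C_1\e d,&x'-t\le y\le0,\\ 0,&y\ge0,\end{cases}
\qquad F_{x'}(d)-F_{x'}(0)\ge-C_1\e d .
$$
Consider the profile $\hat\rho_0=\rho_0+3C_1\e\ind_{[0,d]}$, and let $\hat P$ be the law of the corresponding process. The change adds $3C_1\e\min(y_+,d)$ to $F_{x'}(y)$. The new value of $F_{x'}(y)-F_{x'}(0)$ is at least $2C_1\e d$ at $y=d$, and at most $\frac32C_1\e d$ for $y\le d/2$. So all the new maximizers exceed $d/2$.

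The constants in (\ref{scaled}) do not depend on the profile. Hence there is $b_0$ such that, for $b\ge b_0$,
$$
\hat P\{X_n(nt)\ge n(r-\e)\}\le Ce^{-cn\e^2d}=C\exp(-cb^{2+1/\alpha})\le1/2 .
$$
The laws $P$ and $\hat P$ differ only in $\lceil nd\rceil$ initial Bernoulli variables. Their means stay away from $0$ and $1$ and are changed by at most $3C_1\e$. So $E(d\hat P/dP)^2\le\exp(Cn\e^2d)$, and the Cauchy-Schwarz inequality gives
$$
P\{X_n(nt)<n(r-\e)\}\ge\tfrac14\exp(-Cb^{2+1/\alpha}).
$$
For large $n$ the values $b<b_0$ follow by monotonicity. For the right tail, lower the density on $[-d,0]$ instead. \qed

\section{Proof of Theorem \ref{limthm}}

The bound (\ref{upper}), and its Gaussian version in case (c), make all powers of the rescaled deviation uniformly integrable. So we need only prove convergence in distribution.

In cases (a) and (b) put $\Psi(v)=Y(v)-\kappa|v|^{1+\alpha}$ and
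$$\ell_n=n^{2\alpha/(1+2\alpha)},\qquad\mbox{so that}\quad \sigma_n=n/\sqrt{\ell_n}\quad\mbox{and}\quad(\ell_n/n)^\alpha=1/\sqrt{\ell_n}.$$
In case (c) put $\Psi={\cal B}|_I$, $\ell_n=n$ and $\sigma_n=\sqrt n$. Fix $s\in\RR$, let $x=\fl{nr+s\sigma_n}$, and define $W$ at time $nt$. Then
$$
W(k)=nF_{x/n}(k/n)+V(k),\qquad V(k)=[z_k(0)-nu_0(k/n)]-\xib_{x-k}(nt).
$$
The two terms of $V$ are independent, and $V$ is subgaussian uniformly in $n$.

Let $K_0=4pt$. With probability tending to one, $\zeta(nt)$ agrees with $\zeta(0)$ outside $[-2pnt,2pnt]$. In that case the maxima $W^\pm$ are attained in $|k|\le K_0n$. By Lemma \ref{onelm} and a union bound, also with probability tending to one,
\begin{equation}\label{crude}
\max_{|k|\le K_0n}|\xib_{x-k}(nt)|\le n^{1/3}\log n .
\end{equation}

{\it Step 1: reduction.} The function $H_\Psi$ is nondecreasing. If it has two zeros, then both suprema in its definition are constant between them. Then $0$ maximizes $\Psi(v)+sv/2t$ for an interval of values of $s$. We say in this case that $\Psi$ has a corner at $0$, and we check that this has probability zero.

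In (a) and (b) with $\alpha\ne1$, use the law of the iterated logarithm. For $\alpha=1$, the process $\Psi(v_0+\cdot)-\Psi(v_0)$ has the law of $\Psi-\Psi(0)$ plus a linear function. So the probability of a corner at $v_0$ does not depend on $v_0$. It vanishes because each path has at most countably many corners. In (c), either $0\notin I$, or there are nonzero $y_j\in I$ tending to $0$. In the latter case $\limsup{\cal B}(y_j)/|y_j|=\infty$ by Blumenthal's zero-one law.

Thus $S(\Psi)$ is almost surely the only zero of $H_\Psi$. Let $s$ be a continuity point of its law. By (\ref{X2}) with $h=(\log n)^2$, the convergence
\begin{equation}\label{goal}
(W^+-W^-)/\sqrt{\ell_n}\to H_\Psi(s)\quad\mbox{in distribution}
\end{equation}
implies $P\{X_n(nt)\le x\}\to P\{H_\Psi(s)>0\}=P\{S(\Psi)\le s\}$.

{\it Step 2: the local limit under {\rm(\ref{gap})}.} We claim that in distribution, uniformly on compact sets,
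\begin{equation}\label{local}
\bigl(W(\fl{\ell_nv})-W(0)\bigr)/\sqrt{\ell_n}\to\Psi(v)-\Psi(0)+sv/2t .
\end{equation}
By (\ref{gap}) and (\ref{Gamma}), the term $nF_{x/n}$ contributes $-\kappa|v|^{1+\alpha}+sv/2t$. By the invariance principle and the continuity of $\rho_0$ at $0$, the initial height contributes $\sqrt\chi B$. It remains to treat $\xib$.

If $\alpha>1$, then $\sqrt{\ell_n}\gg n^{1/3}\log n$, and $\xib$ is negligible by (\ref{crude}).

If $\alpha=1$, we use the following theorem of Aggarwal, Corwin and Hegde \cite{ach}, which is a marginal of their Airy sheet limit. For $p\ge1$ and $\rho\in(0,1)$, as $T\to\infty$, the process
$$
v\mapsto-\chi^{-2/3}T^{-1/3}\,\xib_{\fl{(1-2\rho)T+2\chi^{1/3}T^{2/3}v}}(T)
$$
converges in distribution to $\cal A$, uniformly on compact sets. Take $T=nt$. Since $\cal A$ is stationary and reversible, this gives the second term of $Y$.

If $\alpha<1$, choose $\e_n$ with $n^{-1/3}\ll\e_n\ll\ell_n^{-1/2}$, and let $s_n=\gamma(x/nt)$, which tends to $\rho$. On a window $|i-x|\le K\ell_n$, the function $\gamma(i/nt)$ varies by $O(\ell_n/n)=o(\e_n)$. Apply Lemma \ref{sandlm} at the two ends of the window. With probability tending to one, $\eta^{s_n-2\e_n}\le\zeta\le\eta^{s_n+2\e_n}$ throughout the window at time $nt$. The expected number of sites there at which the two bounds differ is $O(\e_n\ell_n)=o(\sqrt{\ell_n})$. So we may replace $\zeta$ by the i.i.d.\ field $\eta^{s_n}$. This contributes a second, independent Brownian motion of variance $\chi$, and (\ref{local}) is proved.

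Lemma \ref{chainlm} passes to the limit and shows that $Y(v)=o(|v|)$ almost surely as $|v|\to\infty$. In particular the suprema in $H_\Psi(s)$ are attained.

{\it Step 3: proof of {\rm(a)}.} For $K\ell_n\le|k|\le K_0n$ and large $n$, (\ref{Philow}) and (\ref{Gamma}) give
$$
nF_{x/n}(k/n)-nF_{x/n}(0)\le-\Bigl(cK^\alpha-\frac{|s|+1}{2t}\Bigr)\frac{|k|}{\sqrt{\ell_n}} .
$$
Apply Lemma \ref{chainlm} with $\e=\ell_n^{-1/2}$ and $\ell=K\ell_n$. Except with probability $Ce^{-cK}$, we have $|V(k)-V(0)|\le2|k|/\sqrt{\ell_n}$ for all these $k$. So for large $K$ and $n$, the maxima $W^\pm$ are attained in $|k|\le K\ell_n$ with probability close to one. Together with (\ref{local}) this proves (\ref{goal}).

For $\alpha=1$, replace $v$ by $\beta v$ and $s$ by $\beta s$. Then $\Psi(v)+sv/2t$ becomes, in law, a positive multiple of
$$\sqrt2B(v)+{\cal A}(v)-a(v-s/a)^2+\mbox{constant}.$$
Since $B$ and $\cal A$ have stationary increments, the set of maximizers has the law of the set for $s=0$, shifted by $s/a$. On each path it is a single point for all but countably many $s$. Hence for $s=0$ it is almost surely a single point $\tau$, whose law is symmetric. At continuity points $P\{Z\le\beta s\}=P\{\tau+s/a>0\}$, so $Z$ has the law of $\beta a\tau$.

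{\it Step 4: proof of {\rm(b)}.} Let $y^-=0<y^+$; the other case is its mirror image. For $s>0$, the right tail version of (\ref{scaled}) with $x'=r$ gives $P\{X_n(nt)>x\}\to0$, since $\sigma_n\gg\sqrt n$.

For $s<0$, the argument of Step 3 applies to $k\le\delta n$, with $\delta$ as in (\ref{Philow}). For $\delta n\le k\le K_0n$, (\ref{Gamma}) and $\Phi\ge0$ give
$$nF_{x/n}(k/n)-nF_{x/n}(0)\le-c|s|\sigma_n.$$
On the other hand, by Lemma \ref{chainlm}, $\max_{|k|\le K_0n}|V(k)-V(0)|$ is $O(\sqrt n)$ in probability. So (\ref{goal}) holds for $s<0$, and the limit is $\min(Z,0)$.

{\it Step 5: proof of {\rm(c)}.} By the invariance principle and (\ref{crude}), $(V(\fl{ny})-V(0))/\sqrt n$ converges to ${\cal B}(y)$, uniformly on $|y|\le K_0$. The variances converge because the cell averages of $\rho_0$ converge to $\rho_0$ in $L^2_{\rm loc}$. By (\ref{Gamma}),
$$
nF_{x/n}(y)=n\max F_r-n\Phi(y)+s\sqrt n\,\gamma\bigl((r-y)/t\bigr)+O(1).
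$$
The term $-n\Phi$ confines the maxima to the zero set of $\Phi$ in the limit. Hence, after a common centering, $W^\pm/\sqrt n$ converge jointly to the maxima of ${\cal B}(y)+s\gamma((r-y)/t)$ over the zeros of $\Phi$ with $0\le\pm y\le K_0$.

A zero outside $[r-t,r+t]$ is joined to an endpoint of this interval by a segment on which $\Phi=0$ and $\rho_0\in\{0,1\}$ almost everywhere. Both terms are constant on that segment, so such zeros may be ignored. On $I$ we have $\gamma((r-y)/t)=\gamma(r/t)+y/2t$. This gives (\ref{goal}) and completes the proof. \qed

\end{document}
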